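\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\orb}{\mathrm{orb}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Contractible closed geodesics and the fundamental group]{Contractible closed geodesics\\ and the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Finsler metric on a closed non-aspherical manifold with infinite virtually nilpotent fundamental group has infinitely many contractible closed geodesics. This applies to all closed manifolds of dimension at least two with fundamental group $\Z$. The same conclusion holds on all closed $3$-manifolds with non-trivial second homotopy group. The metric may be degenerate and need not be reversible.
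\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the number of closed geodesics in a single connected component of the free loop space, that of the contractible loops. By a contractible closed geodesic of a closed Finsler manifold $(M,F)$ we mean a non-constant closed geodesic that is null-homotopic, and we regard two of them as distinct when their images differ. The theorem of Lyusternik and Fet \cite{LF} provides one whenever $M$ is not aspherical, that is, whenever its universal covering is not contractible. The question is whether there must be infinitely many.

For simply connected manifolds this is the classical closed geodesics problem. Gromoll and Meyer \cite{GM} solved it when the free loop space has unbounded Betti numbers. By Vigu\'e-Poirrier and Sullivan \cite{VS}, this covers the manifolds whose rational cohomology needs two generators. For Riemannian metrics, the $2$-sphere was settled by Bangert and Franks \cite{Ban93,Fra}, and recent preprints of OpenAI \cite{OAI} and of Chen, Deng and Zhang \cite{CDZ} treat all spheres and the other compact rank one symmetric spaces. These last results depend on reversibility, since Katok \cite{Kat} found Finsler spheres with finitely many closed geodesics.

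When the fundamental group is infinite, the usual method is to look for one closed geodesic in each of infinitely many free homotopy classes. This is how Bangert and Hingston \cite{BH} dealt with infinite abelian groups; see also \cite{Tai,RT}, and \cite{CM} for generic metrics. Mazzucchelli \cite{Maz} and Macarini and Mazzucchelli \cite{MM} carried the method over to isometry-invariant geodesics, and the general criterion \cite[Thm.~5.1]{MM} explicitly asks for infinitely many components of the path space. Such arguments say nothing about the contractible component. There, infinitude is known when the word problem is unsolvable (see \cite{Nab}) or when the loop homology is large, as on certain connected sums (see \cite{PP} for the growth in the bumpy case). On $S^1\times S^n$, however, the contractible component has bounded Betti numbers. As far as we know, the question was open even for Riemannian metrics on $S^1\times S^2$. Our main result answers it for all infinite fundamental groups of polynomial growth.

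\begin{thm}\label{t:nilpotent}
Let $M$ be a closed connected manifold that is not aspherical and whose fundamental group is infinite and virtually nilpotent. Every Finsler metric on $M$ has infinitely many contractible closed geodesics.
\end{thm}

In particular, if $\pi_1(M)\cong\Z$ and $\dim M\geq2$, the conclusion of Bangert and Hingston's theorem already holds within the trivial homotopy class. Flat tori show that the first hypothesis cannot be dropped, and Katok's examples show that the group must be infinite. The method also reaches some larger fundamental groups.

\begin{thm}\label{t:further}
Every Finsler metric on each of the following manifolds has infinitely many contractible closed geodesics:
\begin{itemize}
\item[(i)] a closed connected $3$-manifold with non-trivial second homotopy group;
\item[(ii)] a product $N\times S^n\times S^1$, where $n\geq2$ and $N$ is any closed connected manifold.
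\end{itemize}
\end{thm}

Together with the case of the $3$-sphere in \cite{OAI}, point (i) gives infinitely many contractible closed geodesics on every closed Riemannian $3$-manifold that is not aspherical. We do not settle the closed geodesics problem for arbitrary infinite fundamental groups, and we do not consider isometries other than the identity.

Both theorems rest on a homological criterion, Theorem~\ref{t:main}. Suppose that a central deck transformation of a nilpotent covering is boundedly homotopic to the identity. The criterion says that, if there are finitely many contractible closed geodesics, then for a large prime $p$ the mod $p$ homology of the contractible loops of the covering vanishes in most degrees. Its proof starts from ideas that we borrow. Playing the Smith inequality against a uniform bound on the lifetime of homology classes is due to Shelukhin \cite{She} for Hamiltonian diffeomorphisms and to \c{C}ineli, Ginzburg and G\"urel \cite{CGG} for Reeb flows. The equality case of an inequality of this kind is central in \cite{OAI}. Local coefficients were used to make loop homology vanish in \cite{AFO}, and equivariant localization on loop spaces appears in \cite{Hin}. The new ingredient is Lemma~\ref{l:main}, which bounds the torsion of loop homology over the group ring. It exploits the fact that $p$-fold iteration multiplies lengths by $p$ but leaves the action of the deck group unchanged. No result of the preprints \cite{OAI,CDZ} enters the proofs.

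\subsection{Organization of the paper}
Section~\ref{s:prelim} fixes the variational setting and collects what we need about iterated closed geodesics and group rings. Section~\ref{s:local} compares the sublevel sets of the energy with their subsets of $p$-fold iterates. Section~\ref{s:lemma} contains the main lemma. In Section~\ref{s:main} we derive the criterion, check that it applies when the fundamental group is nilpotent, and prove Theorems~\ref{t:nilpotent} and~\ref{t:further}.

\section{Preliminaries}\label{s:prelim}

\subsection{The space of contractible loops}
Let $(M,F)$ be a closed connected Finsler manifold of dimension $d$. Let $X\to M$ be a connected regular covering whose deck group $\Gamma$ is non-trivial, torsion-free and nilpotent. We write $\Lambda$ for the space of contractible $W^{1,2}$ loops $\R/\Z\to X$, and we set
\[
E(\gamma)=\int_0^1F(\dot\gamma)^2,\qquad \Lambda^t=\{E<t^2\}\quad (t>0).
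\]
The actions of $\Gamma$ and of the circle $S^1=\R/\Z$ on $\Lambda$ commute and preserve $E$. The quotient $\Lambda/\Gamma$ is the space of contractible loops of $M$. There $E$ satisfies the Palais--Smale condition, and the deformations of Morse theory lift to $\Lambda$.

Unless other coefficients are displayed, homology is taken over $\F_p$, with $p$ prime. For $0<s<t$ we abbreviate
\[
H_j(t)=H_j(\Lambda^t),\qquad H_j(s,t)=H_j(\Lambda^t,\Lambda^s),
\]
and we write $G_j(t)$ and $G_j(s,t)$ for the corresponding $S^1$-equivariant (Borel) homology groups. All of these are left modules over $R=\F_p[\Gamma]$. They are related by the $R$-linear Gysin sequence
\begin{equation}\label{e:gysin}
\cdots\to G_{j+1}\xrightarrow{\ u\ }G_{j-1}\to H_j\to G_j\xrightarrow{\ u\ }G_{j-2}\to\cdots,
\end{equation}
where $u$ is the cap product with the generator of $H^2(BS^1)$.

\subsection{Iterated closed geodesics}
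Until the end of Section~\ref{s:topology} we make the following assumption.
\begin{itemize}
\item[(H1)] $(M,F)$ has finitely many contractible closed geodesics.
\end{itemize}
There are then closed geodesics $\gamma_1,\dots,\gamma_r\in\Lambda$ such that the non-constant critical points of $E$ form the pairwise distinct circles $g\cdot\orb(\gamma_i^m)$, with $g\in\Gamma$ and $m\geq1$. Here we use that the stabilizer in $\Gamma$ of a critical circle is finite, hence trivial. Let $\ell_i$ be the length of $\gamma_i$, and set
\[
\Sigma=\{m\ell_i\mid 1\leq i\leq r,\ m\geq1\}.
\]
The \emph{slope} $\mu_i\geq0$ of $\gamma_i$ and of its iterates is the mean index of $\gamma_i$ divided by $\ell_i$.

For small $t$ the set $\Lambda^t$ retracts onto $X$. If $[s,t)\cap\Sigma=\varnothing$, then $H_*(s,t)=0$. If $[s,t)\cap\Sigma=\{c\}$, then
\begin{equation}\label{e:level}
H_*(s,t)\cong\bigoplus_{m\ell_i=c}R\otimes C_*(\gamma_i^m),\qquad
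G_*(s,t)\cong\bigoplus_{m\ell_i=c}R\otimes C^{S^1}_*(\gamma_i^m),
\end{equation}
where $C_*(\gamma)$ and $C_*^{S^1}(\gamma)$ are the ordinary and equivariant homology of the pair $(\Lambda^c\cup\orb(\gamma),\Lambda^c)$. These isomorphisms are induced by inclusions. In particular, the modules in \eqref{e:level} are free.

\begin{lem}[Bott, Gromoll--Meyer]\label{l:GM}
There are constants $w\geq d$ and $B\geq1$, independent of $p$, such that:
\begin{itemize}
\item[(i)] $\dim C_*(\gamma_i^m)\leq B$, and $C_j(\gamma_i^m)=0$ unless $|j-\mu_im\ell_i|\leq w$;
\item[(ii)] for each $j>w$, the sum of $\dim C_*(\gamma_i^m)$ over all $(i,m)$ with $|j-\mu_im\ell_i|\leq w$ is at most $B$.
\end{itemize}
\end{lem}

\begin{proof}
Point (i) is classical \cite{Bot,GM}; for Finsler metrics see \cite[Sect.~6]{Rad}, \cite[Sect.~3]{BL} and \cite{Lu}. We recall why the field plays no role. The index of $\gamma_i^m$ differs from its mean index by a bounded amount, and its nullity is less than $2d$. The local homology of $E$ on a slice at $\gamma_i^m$ is, up to a shift by the index, that of its restriction to a characteristic submanifold. Only finitely many such restrictions occur as $m$ varies, and each has finitely generated integral local homology. The Wang sequence then bounds $C_*(\gamma_i^m)$. In point (ii) only positive slopes contribute, each with a bounded number of iterates, so it suffices to enlarge $B$.
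\end{proof}

We call the intervals $[\mu_is-w,\mu_it+w]$ the \emph{bands} of the pair $(s,t)$. By the lemma, $H_j(s,t)$ vanishes when $j$ lies in no band. If $t-s$ stays bounded and $s\to\infty$, bands of different slopes move arbitrarily far apart.

\subsection{The group ring}\label{s:ring}
The group ring over $\F_p$ of a finitely generated torsion-free nilpotent group is a Noetherian domain \cite{Pas}. Hence $R$ has a skew field of fractions $K$, and the functor $P\mapsto P_K=K\otimes_RP$ is exact. The rank $\rk P=\dim_KP_K$ vanishes exactly when $P$ is a torsion module.

Let $z\neq1$ be a central element of $\Gamma$ such that $\Gamma/\langle z\rangle$ is torsion-free, and set
\[
x=z-1\in R.
\]
Then $x$ is central, and $\bar R=R/xR=\F_p[\Gamma/\langle z\rangle]$ is again a Noetherian domain.

\begin{lem}\label{l:chain}
Let $P_0\supseteq P_1\supseteq\dots\supseteq P_n$ be free $R$-modules with $\rk P_0\leq B$ and $x^2P_0\subseteq P_n$. At most $2B$ of the inclusions are strict.
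\end{lem}

\begin{proof}
Using ranks over $\bar R$, set
\[
\rho_i=\rk\big((P_i+xP_0)/xP_0\big)+\rk\big((P_i\cap xP_0)/x^2P_0\big)\in[0,2B].
\]
Both summands are non-increasing in $i$. We claim that $\rho_i=\rho_{i+1}$ forces $P_i=P_{i+1}$.

Suppose that $\rho_i=\rho_{i+1}$ and let $f\in P_i$. Equality of the first summands gives $c_1\in R\setminus xR$ and $f'\in P_{i+1}$ with $c_1f-f'\in P_i\cap xP_0$. Equality of the second summands gives $c_2\in R\setminus xR$ with $c_2(c_1f-f')\in P_{i+1}$. Thus $cf\in P_{i+1}$, where $c=c_2c_1\notin xR$.

If $P_i\neq P_{i+1}$, then, as $x^2$ annihilates the quotient, we can choose $f\notin P_{i+1}$ with $xf\in P_{i+1}$. Now $c(xf)=x(cf)\in xP_{i+1}$. Since $P_{i+1}/xP_{i+1}$ is free over the domain $\bar R$, we get $xf\in xP_{i+1}$. Hence $f\in P_{i+1}$, a contradiction.
\end{proof}

\section{Localization}\label{s:local}

\subsection{The fixed loops}
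A loop of $\Lambda$ fixed by $\Z/p\subset S^1$ is a $p$-fold iterate $\zeta^p$. If $\zeta$ is not contractible, the shortest loop freely homotopic to its projection is a closed geodesic of order $p$ in $\pi_1(M)$. By (H1) this happens for finitely many primes, which we exclude until the end of Section~\ref{s:criterion}. The fixed set of $\Z/p$ in $\Lambda^t$ is then a copy of $\Lambda^{t/p}$, and this identification commutes with $\Gamma$.

Let $\Phi_j(t)$ and $\Phi_j(s,t)$ be the $S^1$-equivariant homology groups of the fixed sets of $\Lambda^t$ and $(\Lambda^t,\Lambda^s)$. Inclusion induces $R[u]$-linear maps
\[
\iota:\Phi_*\to G_*.
\]
If $\Z/p$ acts trivially on an $S^1$-space $Z$, there is a natural map $Z\times B(\Z/p)\to Z\times_{S^1}ES^1$. The even homology of $B(\Z/p)$ maps isomorphically onto $H_*(BS^1)$, so comparing Serre spectral sequences gives
\begin{equation}\label{e:Phi}
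\Phi_j(s,t)\cong\bigoplus_{i\geq0}H_{j-2i}(s/p,t/p),
\end{equation}
and likewise for $\Phi_j(t)$. This isomorphism is $R$-linear and commutes with inclusions and connecting homomorphisms. The operator $u$ kills the summand $i=0$ and shifts the others identically. In particular, $u$ is surjective on $\Phi_*$.

When $[s,t)\cap\Sigma=\{c\}$, the map $\iota$ splits according to \eqref{e:level}. We denote by $\iota_{i,m}$ its component with values in $C^{S^1}_*(\gamma_i^m)$. The source of $\iota_{i,m}$ in degree $j$ is $\bigoplus_{k\geq0}C_{j-2k}(\gamma_i^{m/p})$ if $p$ divides $m$, and is zero otherwise.

\begin{lem}\label{l:loc}
\leavevmode
\begin{itemize}
\item[(i)] For each $t$, the map $\iota:\Phi_j(t)\to G_j(t)$ is bijective for all large $j$.
\item[(ii)] $C_j^{S^1}(\gamma_i^m)=0$ for $j<\mu_im\ell_i-w$, and $\iota_{i,m}$ is bijective in all degrees $j>\mu_im\ell_i+w$.
\end{itemize}
\end{lem}

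\begin{proof}
For a large multiple $k$ of $p$, the set $\Lambda^t$ retracts $\Z/p$-equivariantly onto its subspace of broken geodesics with $k$ equally spaced vertices. This is an open subset of $X^k$ on which $\Z/p$ acts smoothly. Hence the $\Z/p$-equivariant homology of $\Lambda^t$ relative to its fixed set vanishes above degree $kd$. That homology surjects onto the $S^1$-equivariant one, because the two Borel constructions are related by a circle bundle with Euler class $pu=0$. This proves (i), and with it the same statement for pairs.

The vanishing in (ii) follows from \eqref{e:gysin} and Lemma~\ref{l:GM}. For the same reason, if $j>\mu_im\ell_i+w$, then $u$ is bijective from degree $j+2$ to degree $j$ on both the source and the target of $\iota_{i,m}$. By (i), $\iota_{i,m}$ is bijective in large degrees, and so it is bijective in this whole range.
\end{proof}

If $[s,t)\cap p\Sigma=\varnothing$, no critical circle with length in $[s,t)$ is fixed. In that case point (ii) shows that $G_j(s,t)$ vanishes outside the bands.

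\subsection{Degrees between the bands}\label{s:gaps}
Fix $\lambda>0$ and a number $\theta>0$ that is not a slope. We consider pairs $(s,t)$ contained in an interval $J$ of length $\lambda$. Let $\Phi^\theta_j(s,t)$ be the sum of those summands in \eqref{e:Phi} with $j-2i<\theta s/p$. If $J$ is far enough from the origin, all the thresholds $\theta s/p$ lie well inside one gap between the bands of $J/p$. Then $\Phi^\theta_*$ collects the contributions of the slopes below $\theta$, and the exact sequences of triples in $J$ restrict to exact sequences for $\Phi^\theta_*$.

\begin{lem}\label{l:gap}
Let $J$ be far enough from the origin, depending on $p,\lambda,\theta$, and let $s<t$ lie in $J$. Suppose that the integer $j$ satisfies
\[
j\geq\mu t+w+3\ \text{ for all slopes }\mu<\theta,\qquad
j\leq\mu s-w-3\ \text{ for all slopes }\mu>\theta.
\]
Then $u^n\iota:\Phi^\theta_{j+2n}(s,t)\to G_j(s,t)$ is bijective for every $n\geq0$.
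\end{lem}

\begin{proof}
By \eqref{e:Phi}, the map $u:\Phi^\theta_{k+2}\to\Phi^\theta_k$ is bijective for $k\geq j-1$, so we may take $n=0$. We show that $\iota:\Phi^\theta_k(s,t)\to G_k(s,t)$ is bijective for $j-1\leq k\leq j+2$, by induction on the cardinality of $[s,t)\cap\Sigma$. The hypothesis on $j$ is inherited by smaller pairs.

For a single critical level this is Lemma~\ref{l:loc}(ii). The circles of slope above $\theta$ contribute to neither side, and $\iota_{i,m}$ is bijective for the others. In general, divide $[s,t)$ into two intervals, each with fewer critical levels. The five lemma gives the assertion for $k=j$ and $k=j+1$. Since $H_k(s,t)=0$ for $j\leq k\leq j+2$, the maps $u:G_{j+1}\to G_{j-1}$ and $u:G_{j+2}\to G_j$ are bijective. This gives the two remaining degrees.
\end{proof}

\subsection{Translating loops}
A deck transformation $z$ is \emph{boundedly homotopic to the identity} if there are $W^{1,2}$ paths $\sigma_y:[0,1]\to X$ from $y$ to $zy$ that depend continuously on $y\in X$ and have uniformly bounded energy. No equivariance is required of them. Until the end of Section~\ref{s:criterion} we add the following assumption.
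\begin{itemize}
\item[(H2)] Some central element $z\neq1$ of $\Gamma$, with $\Gamma/\langle z\rangle$ torsion-free, is boundedly homotopic to the identity.
\end{itemize}
As before, $x=z-1$. The next homotopy is in the spirit of Bangert's device of moving a long curve one piece at a time \cite{Ban80}.

\begin{lem}\label{l:translate}
There is $\kappa>0$, independent of $p$ and $t$, such that $x$ annihilates the image of $H_*(t)\to H_*(t+\kappa)$ and the image of $\Phi_*(t)\to\Phi_*(t+p\kappa)$.
\end{lem}

\begin{proof}
Let $c^2$ bound the energies of the paths $\sigma_y$ and of their reverses $\bar\sigma_y$. For $\gamma\in\Lambda^t$ and $\tau\in[0,1]$, form the loop
\[
\gamma|_{[0,\tau]}*\sigma_{\gamma(\tau)}*(z\gamma)|_{[\tau,1]}*\bar\sigma_{\gamma(0)}.
\]
Give each of the two inserted paths the time $c/(t+2c)$, and rescale the time on the two arcs by the factor $t/(t+2c)$. The loop depends continuously on $(\gamma,\tau)$, and its energy is at most
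\[
(t+2c)\big(E(\gamma)/t+2c\big)<(t+2c)^2.
\]
For $\tau=1$ it is $\gamma$ with a path traversed back and forth, and for $\tau=0$ it is $z\gamma$ with such a path. Retracting that path and restoring the parametrization does not increase the energy. So $z$ is homotopic to the inclusion as a map $\Lambda^t\to\Lambda^{t+2c}$. This proves the first assertion with $\kappa=2c$, and the second follows from \eqref{e:Phi}.
\end{proof}

Since $x$ is invertible in $K$, the two maps in the lemma vanish over $K$. Therefore
\begin{equation}\label{e:front}
H_j(t)_K\hookrightarrow H_j(t-\kappa,t)_K\qquad\text{for all }t>\kappa.
\end{equation}

\subsection{Tight levels}
Let $D(t)=\sum_j\rk H_j(t)$. The number of points of $\Sigma$ in an interval of length $\kappa$ is bounded. Hence, by \eqref{e:front} and Lemma~\ref{l:GM}, the function $D$ is bounded on $(0,\infty)$. The next lemma is the Smith inequality together with its error term.

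\begin{lem}\label{l:smith}
$D(t)=D(t/p)+2\dim_K\coker\big(u:G_*(t)_K\to G_*(t)_K\big)$.
\end{lem}

\begin{proof}
By \eqref{e:gysin}, $D(t)=\dim\ker u+\dim\coker u$. For large $n$, view $u$ as a map from the part of degree at most $n$ to the part of degree at most $n-2$. Both are finite dimensional, so
\[
\dim\ker u-\dim\coker u=\rk G_n(t)+\rk G_{n-1}(t).
\]
By Lemma~\ref{l:loc}(i) and \eqref{e:Phi}, the right-hand side equals $D(t/p)$.
\end{proof}

We call the level $t$ \emph{tight} if $D(t)=D(t/p)$ or, equivalently, if $u$ is surjective on $G_*(t)_K$.

\begin{lem}\label{l:density}
Suppose that $\Sigma\neq\varnothing$, and fix $p$ and $\lambda>0$. The set of $t\in(0,T]$ within distance $\lambda$ of a non-tight level has measure $o(T)$ as $T\to\infty$.
\end{lem}

\begin{proof}
For each $\tau\in[1,p)$, the integers $D(p^k\tau)$ form a bounded non-decreasing sequence, so $p^k\tau$ is tight for all large $k$. By dominated convergence, the non-tight levels in $[p^k,p^{k+1})$ have measure $o(p^k)$. Those in $(0,T]$ thus have measure $o(T)$.

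Tightness is constant on each interval $(c,c']$ between consecutive points of $\Sigma$, and these intervals have length at most $\ell_1$. It suffices to show that only $o(T)$ of those meeting $(0,T]$ are non-tight. Fix a small $\eta>0$. By the measure estimate, $o(T)$ non-tight intervals have length at least $\eta$. A shorter interval has endpoints $m\ell_i$ and $m'\ell_k$ with $\ell_i/\ell_k$ irrational. By equidistribution of the multiples of $\ell_i$ modulo $\ell_k$, there are at most $A\eta T+o(T)$ such intervals, with $A$ independent of $\eta$. Now let $\eta\to0$.
\end{proof}

\section{The main lemma}\label{s:lemma}

\subsection{Statement and outline of the proof}
We call an interval $[a,b)$ \emph{clean} if it is disjoint from $p\Sigma$ and every level in $[a-p\kappa,b]$ is tight. Set
\[
e=\kappa\max_i\mu_i+w+4.
\]
Like $B$, this constant does not depend on $p$.

\begin{lem}\label{l:main}
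Fix $p$, a length $L>0$ and a slope $\mu>0$. Let $[a,b)$ be a clean interval of length $L$, with $a$ large enough. Then $H_j(a,b)$ is non-zero for at most $4B+2$ integers $j$ in $I=[\mu a+e,\mu b-e]$.
\end{lem}

The point is that the bound depends neither on $L$ nor on $p$. The proof has three parts. First, tightness forces the modules $G_j(a,b)$ to be free, and $u$ to be injective on them in the range $I$. The groups $H_j(a,b)$ are then the successive quotients of two chains of free modules. Next, classes of $G_*(a,b)$ can be represented by fixed loops, where $u$ is surjective. Passing to the fixed loops and back costs only a factor $x^2$, by Lemma~\ref{l:translate}, so $x^2$ annihilates the total quotient of each chain. Lemma~\ref{l:chain} then limits the number of non-zero steps.

Throughout this section we set
\[
a'=a-2p\kappa,\qquad a''=a-p\kappa,\qquad b'=b+p\kappa.
\]
For $t>a$, we denote by $\partial$ the connecting homomorphisms $G_j(a,t)\to G_{j-1}(a'',a)$ and $\Phi_j(a,t)\to\Phi_{j-1}(a'',a)$. The length of $J=[a',b']$ is fixed. We take $a$ so large that Section~\ref{s:gaps} applies to $J$, that bands of different slopes are far apart, and that $\mu a>w$.

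\subsection{Freeness}

\begin{lem}\label{l:free}
For $j\in I$, the module $G_j(a,b)$ is free of rank at most $B$, and both $\partial$ and $u$ are injective on it.
\end{lem}

\begin{proof}
Let $t\in(a,b]$. The operator $u$ is surjective on $G_*(t)_K$. It is nilpotent on $G_*(a,t)$, which vanishes outside the bands. So the map $G_*(t)_K\to G_*(a,t)_K$ is zero, and
\begin{equation}\label{e:inj}
G_*(a,t)_K\hookrightarrow G_{*-1}(a)_K.
\end{equation}
It follows that $G_*(a,s)\to G_*(a,t)$ is injective over $K$ for $a<s<t\leq b$. Suppose that $G_*(a,s)$ is free and that $[s,t)$ contains one point of $\Sigma$. Then this map is injective over $R$, and we have an exact sequence
\[
0\to G_*(a,s)\to G_*(a,t)\to G_*(s,t)\to0.
\]
It splits by \eqref{e:level}. By induction, $G_j(a,b)$ is the direct sum of the free modules $R\otimes C_j^{S^1}(\gamma_i^m)$ with $m\ell_i\in[a,b)$. By Lemma~\ref{l:loc}(ii), only terms with $|j-\mu_im\ell_i|\leq w$ occur, and the Gysin sequence gives $\dim C_j^{S^1}\leq\dim C_*$. So the rank is at most $B$ by Lemma~\ref{l:GM}(ii).

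Since $a''$ is tight, Lemma~\ref{l:loc}(i) shows that $\iota:\Phi_*(a'')_K\to G_*(a'')_K$ is onto in every degree. By Lemma~\ref{l:translate}, the map $G_*(a'')_K\to G_*(a)_K$ is therefore zero, so $G_*(a)_K$ injects into $G_*(a'',a)_K$. With \eqref{e:inj}, this makes $\partial$ injective over $K$, and hence on the free module $G_j(a,b)$.

Finally, for $j\in I$, the degree $j$ lies in no band of $(b-\kappa,b)$, and $j-1$ lies in no band of $(a-\kappa,a)$. By \eqref{e:front}, $H_j(b)_K$ and $H_{j-1}(a)_K$ vanish, and so does $H_j(a,b)_K$. By \eqref{e:gysin}, $u$ is injective on $G_j(a,b)_K$, and hence on $G_j(a,b)$.
\end{proof}

\subsection{Divisibility}

\begin{lem}\label{l:divide}
If the integers $j_1\leq j_2=j_1+2n$ belong to $I$, then
\[
x^2\,G_{j_1}(a,b)\subseteq u^nG_{j_2}(a,b).
\]
\end{lem}

\begin{proof}
Choose $0<\theta_-<\mu<\theta_+$ so that $\mu$ is the only slope in $[\theta_-,\theta_+]$. Choose an integer $j_0\equiv j_1$ mod $2$ with
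\[
\mu a'-w-5\leq j_0\leq\mu a'-w-3.
\]
Let $g\in G_{j_1}(a,b)$.

\emph{Step 1: passing to the fixed loops.} Lemma~\ref{l:gap} applies to the pair $(a',a)$, the threshold $\theta_+$ and the degree $j_1-1$. So the boundary of $g$ in $G_{j_1-1}(a',a)$ equals $\iota(y')$ for some $y'\in\Phi_{j_1-1}(a',a)$. The image $y\in\Phi_{j_1-1}(a'',a)$ of $y'$ satisfies
\[
\iota(y)=\partial g.
\]
The boundary of $y$ in $\Phi_*(a'')$ comes from $\Phi_*(a')$, and so $x$ annihilates it by Lemma~\ref{l:translate}. Thus $xy$ is the image of a class in $\Phi_*(a)$. By the same lemma, $x$ times that class vanishes in $\Phi_*(b')$. Therefore $x^2y$ vanishes in $\Phi_*(a'',b')$, and there is $v\in\Phi_{j_1}(a,b')$ with
\begin{equation}\label{e:v}
\partial v=x^2y.
\end{equation}

\emph{Step 2: removing the lower slopes.} Set $\pi=u^{(j_1-j_0)/2}\iota$. By Lemma~\ref{l:gap} in degrees $j_0$ and $j_0-1$, the maps
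\[
\pi:\Phi^{\theta_-}_{j_1}(a,b')\to G_{j_0}(a,b'),\qquad
\pi:\Phi^{\theta_-}_{j_1-1}(a'',a)\to G_{j_0-1}(a'',a)
\]
are bijective. Let $v_0\in\Phi^{\theta_-}_{j_1}(a,b')$ satisfy $\pi(v_0)=\pi(v)$. As $j_0$ lies in no band of $(a,b)$, we have $G_{j_0}(a,b)=0$, and so
\[
\pi(\partial v_0)=\pi(\partial v)=x^2\,\partial\big(u^{(j_1-j_0)/2}g\big)=0.
\]
Since $\partial v_0\in\Phi^{\theta_-}_{j_1-1}(a'',a)$, this gives $\partial v_0=0$. Replacing $v$ by $v-v_0$, we keep \eqref{e:v} and obtain $\pi(v)=0$.

\emph{Step 3: returning to the interval $[a,b)$.} As $u$ is surjective on $\Phi_*$, we can write $v=u^nv'$ with $v'\in\Phi_{j_2}(a,b')$. By Step 2, $u^{(j_2-j_0)/2}$ annihilates $\iota(v')$. No degree in $[j_0,j_2]$ lies in a band of $(b,b')$, so by \eqref{e:gysin} this power of $u$ is injective on $G_{j_2}(b,b')$. Hence $\iota(v')$ vanishes in $G_{j_2}(b,b')$, and it is the image of some $g'\in G_{j_2}(a,b)$. Now
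\[
\partial(u^ng')=\iota(\partial v)=x^2\iota(y)=\partial(x^2g).
\]
By Lemma~\ref{l:free} we conclude that $u^ng'=x^2g$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Lemma~\ref{l:main}]
Let $j_1$ and $j_2=j_1+2n$ be the least and the greatest integer of a given parity in $I$. Set $P_i=u^iG_{j_1+2i}(a,b)$ for $0\leq i\leq n$. By Lemmas~\ref{l:free} and~\ref{l:divide}, these modules form a chain as in Lemma~\ref{l:chain}. For $0\leq i<n$ and $j=j_1+2i+1$, the injectivity of $u$ and the Gysin sequence give
\[
H_j(a,b)\cong G_{j-1}(a,b)/uG_{j+1}(a,b)\cong P_i/P_{i+1}.
\]
At most $2B$ of these groups are non-zero. The two parities together cover all integers in $I$ except the first and the last.
\end{proof}

\section{The homological multiplicity result}\label{s:main}

\subsection{The criterion}\label{s:criterion}

\begin{thm}\label{t:main}
Let $X$ be a regular covering of a closed Finsler manifold, with torsion-free nilpotent deck group, and let $\Lambda$ be its space of contractible loops. If \textup{(H1)} and \textup{(H2)} hold, there is a constant $A$ such that, for every large prime $p$,
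\[
\limsup_{T\to\infty}\frac1T\,\#\big\{j\leq T\ \big|\ H_j(\Lambda;\F_p)\neq0\big\}\leq\frac{A}{\sqrt p}.
\]
\end{thm}

\begin{proof}
If $\Sigma$ is empty, then $H_*(\Lambda)=H_*(X)$ and there is nothing to prove. Otherwise fix $p$, set $L=\sqrt p$, and divide $[0,\infty)$ into the intervals $W_n=[nL,(n+1)L)$. Let $\beta=\sum_i1/\ell_i$. The set $p\Sigma$ has at most $\beta T/p$ points in $[0,T]$. So, by Lemma~\ref{l:density}, Lemma~\ref{l:main} applies to all but $\beta T/p+o(T)$ of the intervals $W_n$ that meet $[0,T]$.

Let $\mu>0$ be a slope. Given a degree $j\geq0$, let $W_n=[a,b)$ be the interval containing $j/\mu$. We call $j$ \emph{$\mu$-ordinary} if Lemma~\ref{l:main} applies to $W_n$, if $j\in[\mu a+e,\mu b-e]$, and if $H_j(a,b)=0$. An interval to which the lemma applies accounts for at most $2e+4B+4$ degrees that are not $\mu$-ordinary. Any other interval accounts for at most $\mu L+1$. The upper density of these degrees is therefore at most
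\[
\frac{2e+4B+4}{\mu L}+\frac{\beta(\mu L+1)}{\mu p}=O(p^{-1/2}).
\]

Now suppose that $j>w$ is $\mu$-ordinary for every positive slope $\mu$. A critical circle with non-zero critical group in degree $j$ has a positive slope $\mu$ and a length $c$ with $|j-\mu c|\leq w<e$. So $c$ lies in the same interval $W_n$ as $j/\mu$, and the homology of that interval vanishes in degree $j$. The other intervals contain no such circle, and $H_j(X)=0$ because $j>d$. Thus every step of the filtration of $\Lambda$ by the sets $\Lambda^{nL}$ has zero homology in degree $j$, and $H_j(\Lambda)=0$.
\end{proof}

\subsection{The topology of the covering}\label{s:topology}
In this subsection we assume (H1) but not (H2), and $p$ is any prime. Our goal is to show that, for the universal covering, (H2) holds on a subgroup of finite index. Let $\Omega\subset\Lambda$ be the subspace of loops based at a fixed point.

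\begin{lem}\label{l:suspension}
For every $k\geq2$, the image $V$ of the homology suspension $H_{k-1}(\Omega)\to H_k(X)$ is finite dimensional over $\F_p$.
\end{lem}

\begin{proof}
The suspension is the restriction of the map $\tau:H_{k-1}(\Lambda)\to H_k(X)$ given by crossing with $[S^1]$ and evaluating. Its image does not depend on the base point. So $V$ is a submodule of $H_k(X)$, and it is finitely generated over $R$.

For $m\geq1$, the iterated coproduct of $H_*(\Lambda)$ followed by $\tau^{\otimes m}$ defines a map
\[
\Psi:H_{m(k-1)}(\Lambda)\to H_k(X)^{\otimes m},
\]
which is $R$-linear for the diagonal action on the target. The coproduct of $H_*(\Omega)$ is multiplicative, and the suspension kills products of classes of positive degree. Hence the Pontryagin product of $\alpha_1,\dots,\alpha_m\in H_{k-1}(\Omega)$ is sent to
\[
\sum_{\varrho\in\mathfrak S_m}\mathrm{sign}(\varrho)^{k-1}\,\tau(\alpha_{\varrho(1)})\otimes\dots\otimes\tau(\alpha_{\varrho(m)}).
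\]
The image of $\Psi$ thus contains the module $V_m$ of signed symmetrizations of elements of $V^{\otimes m}$. For $m>w$, Lemma~\ref{l:GM} shows that $H_{m(k-1)}(\Lambda)$ is finitely generated over the Noetherian ring $R$. Then so is $V_m$.

Suppose that $V$ is infinite dimensional. The image of $\Gamma$ in $\mathrm{GL}(V)$ is then an infinite finitely generated nilpotent group, so it has a central element $g$ of infinite order. If each of finitely many generators of $V$ had a finite $g$-orbit, a power of $g$ would be trivial. Since $\F_p$ is finite, there is therefore $v\in V$ such that $v,gv,g^2v,\dots$ are linearly independent.

Let $g_i$ denote the action of $g$ on the $i$-th factor of $V^{\otimes m}$. The tensor $v^{\otimes m}$ generates a free module over $\F_p[g_1,\dots,g_m]$. This module contains the signed symmetrization $\xi\neq0$ of $v\otimes gv\otimes\dots\otimes g^{m-1}v$. The $m$ elementary symmetric polynomials in the $g_i$ are $R$-linear endomorphisms of $V_m$. Applying to $\xi$ their monomials of degree at most $n$ gives at least $n^m/m!$ linearly independent vectors. On the other hand, these vectors lie in the span of the translates of a finite generating set of $V_m$ by a ball of radius $O(n)$ in $\Gamma$. That span has dimension $O(n^\nu)$, where $\nu$ is the degree of polynomial growth of $\Gamma$. For $m>\nu$ this is a contradiction.
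\end{proof}

\begin{lem}\label{l:cover}
Suppose that $M$ is orientable, and that $X$ is simply connected and not contractible. Then $X$ is homotopy equivalent to a finite complex, and $H^*(X;\Q)$ is generated by one non-zero class of positive degree. Moreover, the deck transformations that are homotopic to the identity form a subgroup of finite index in $\Gamma$.
\end{lem}

\begin{proof}
\emph{Step 1: $H_*(X;\F_p)$ is finite for every $p$.} Otherwise, let $k$ be the least degree in which it is infinite. By the Serre spectral sequence of the path fibration, $H_i(\Omega)$ is finite for $i<k-1$. The transgressive classes therefore have finite codimension in $H_k(X)$. They form the image of the suspension, and this contradicts Lemma~\ref{l:suspension}.

\emph{Step 2: the rational homology is finite dimensional and non-trivial.} The groups $H_k(X;\Z)$ are finitely generated over the Noetherian ring $\Z[\Gamma]$. By a lemma of Hall \cite{Hal}, a finitely generated $\Z[\Gamma]$-module has a free abelian subgroup whose quotient is a torsion group involving finitely many primes. Hence $H_*(X;\Z[1/q])$ is free over $\Z[1/q]$ for some $q\geq1$, and it has finite rank by Step 1. Hall's lemma also shows that a simple $\Z[\Gamma]$-module is not a $\Q$-vector space, so that it is annihilated by a prime. Some $H_k(X;\Z)$ with $k>0$ is non-zero and has a simple quotient. Thus $X$ is not $\F_p$-acyclic for at least one $p$.

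For each $p$, let $n(p)$ be the top degree of $H_*(X;\F_p)$. A finite-index subgroup $\Gamma'\subset\Gamma$ acts trivially on this finite group. It is the fundamental group of a closed orientable nilmanifold, whose dimension is the Hirsch length $h$ of $\Gamma$. The corner term $E^2_{h,n(p)}$ of the spectral sequence of $X\to X/\Gamma'$ is non-zero and survives, so $n(p)=d-h$. This number $n$ is therefore positive and independent of $p$, and it is also the top degree of $H_*(X;\Q)$. The rational spectral sequence and Poincar\'e duality for $\Gamma$ give
\begin{equation}\label{e:top}
H_n(X;\Q)^\Gamma\cong H_h(\Gamma;H_n(X;\Q))\cong H_d(M;\Q)\neq0.
\end{equation}

\emph{Step 3: $\Lambda$ has bounded Betti numbers.} Fix $p\nmid q$. The homology $H_*(\Lambda)$ is naturally isomorphic to the Hochschild homology of the chain algebra of $\Omega$ \cite{Goo}. This algebra has a minimal model that is a tensor algebra on the desuspension of $\tilde H_*(X)$, and a self-map of X is represented, up to homotopy, by an endomorphism of the model \cite{AH,FHT}. There are finitely many generators, all of positive degree, and the field is finite. So the model has finitely many endomorphisms. Consequently, a finite-index subgroup $\Gamma_0\subset\Gamma$ acts trivially on $H_*(\Lambda)$ in all degrees at once.

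Polycyclic groups are good in the sense of Serre \cite[Sect.~I.2.6]{Ser}. We can thus choose finite-index subgroups $\Gamma_0\supset\Gamma_1\supset\dots\supset\Gamma_h$ such that each inclusion induces zero on mod $p$ homology in positive degrees. Consider the spectral sequences
\[
E^2_{k,j}=H_k(\Gamma_i)\otimes H_j(\Lambda)\ \Longrightarrow\ H_{k+j}(\Lambda/\Gamma_i).
\]
The map from the one for $\Gamma_{i+1}$ to the one for $\Gamma_i$ is the identity on the column $E^2_{0,*}$ and is zero on the other columns. By induction on $i$, the differentials $d^2,\dots,d^{i+1}$ into the column $k=0$ vanish for $\Gamma_i$. Hence $H_j(\Lambda)$ injects into $H_j(\Lambda/\Gamma_h)$. By Lemma~\ref{l:GM}, the latter has dimension at most $B\,[\Gamma:\Gamma_h]$ for $j>w$.

The groups $H_j(\Lambda;\Z[1/q])$ are finitely generated over $\Z[1/q]$, because those of $X$ are. So the rational Betti numbers of $\Lambda$ are bounded too. For a simply connected space with finite dimensional rational cohomology, this means that the cohomology algebra has a single generator \cite{VS}.

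\emph{Step 4: conclusion.} Each $H_k(X;\Q)$ has dimension at most one. By \eqref{e:top}, $\Gamma$ fixes the top power of the generator, so it acts on each $H_k(X;\Q)$ by signs. The quotient of $H_k(X;\Z)$ by its torsion subgroup is then a finitely generated abelian group. The torsion subgroup is finitely generated over $\Z[\Gamma]$, so it has bounded exponent. Its elements annihilated by a prime $p$ form a quotient of the finite group $H_{k+1}(X;\F_p)$, so it is finite. Thus $H_*(X;\Z)$ is finitely generated, and $X$ is homotopy equivalent to a finite complex.

The Sullivan minimal model of $X$ has either one odd generator, or an even generator $\alpha$ and an odd generator whose differential is a power of $\alpha$. In both cases, an automorphism that acts trivially on cohomology is the identity. So $\Gamma$ has finite image in the set of homotopy classes $[X,X_\Q]$. For a simply connected finite complex, the map $[X,X]\to[X,X_\Q]$ has finite fibers \cite[Sect.~II.5]{HMR}. Hence $\Gamma$ has finite image in $[X,X]$.
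\end{proof}

\begin{lem}\label{l:bounded}
Suppose that $X$ is simply connected and homotopy equivalent to a finite complex. If a central element $z\neq1$ of $\Gamma$ is homotopic to the identity, then it is boundedly homotopic to the identity.
\end{lem}

\begin{proof}
Let $Y$ be the space of $W^{1,2}$ paths joining two given points of $X$. We claim that for every $c$ there is $c'$ such that each map $(D^k,\partial D^k)\to(Y,\{E\leq c\})$ with $k\leq d$ is homotopic, relative to the boundary, to a map into $\{E\leq c'\}$.

The space $Y$ is equivalent to the loop space of a simply connected finite complex. So there are homotopy inverse maps $\varphi:Y\to Z$ and $\psi:Z\to Y$, where $Z$ is a connected CW complex with finite skeleta. The set $\{E\leq c\}$ deforms within itself into a compact set $Q$ of broken geodesics. After adding a collar, we may therefore assume that the boundary of the given map $f$ lies in $Q$. Let $Z'$ be a finite subcomplex containing $\varphi(Q)$ and the $d$-skeleton of $Z$. Then $\varphi f$ can be deformed into $Z'$ relative to the boundary. So $f$ can be deformed, relative to the boundary, into the union of $\psi(Z')$ and the track of $Q$ under a fixed homotopy from the identity to $\psi\varphi$. This union is compact and independent of $f$, which proves the claim.

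The spaces of paths from $y$ to $zy$ form a bundle over $X$. It is $\Gamma$-equivariant because $z$ is central, and a smooth homotopy from the identity to $z$ is a section of it. Lift a fine triangulation of $M$ to $X$. Over a simplex, trivialize the bundle by a smooth family of compactly supported diffeomorphisms of $X$ that move the two endpoints. This changes energies by a bounded factor. There are finitely many simplices modulo $\Gamma$, so the claim applies to all of them with common constants. Thus a section with bounded energy over the $(k-1)$-skeleton is homotopic to one with bounded energy over the $k$-skeleton. Induction on $k\leq d$ gives the lemma.
\end{proof}

\subsection{Proofs of the theorems}
Notice that (H1) passes from $M$ to its finite coverings.

\begin{proof}[Proof of Theorem~\ref{t:nilpotent}]
Suppose that (H1) holds, and let $X$ be the universal covering. After passing to a finite covering, $M$ is orientable and $\Gamma=\pi_1(M)$ is non-trivial, torsion-free and nilpotent. By Lemma~\ref{l:cover}, after passing to a further finite covering, every element of $\Gamma$ is homotopic to the identity. The center of $\Gamma$ is a non-trivial free abelian group with torsion-free quotient. Let $z$ be a member of a basis of the center. Then $\Gamma/\langle z\rangle$ is torsion-free, and (H2) holds by Lemma~\ref{l:bounded}.

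Let $\alpha$ be the generator of $H^*(X;\Q)$, and let $k\geq2$ be its degree. If $k$ is odd, then $H_j(\Lambda;\Q)\neq0$ for all multiples $j$ of $k-1$. If $k$ is even and $\alpha^l$ is the first vanishing power, then $H_j(\Lambda;\Q)\neq0$ for all $j=k-1+m(kl-2)$ with $m\geq0$; see \cite{VS}. The integral homology groups of $\Lambda$ are finitely generated. Hence $H_j(\Lambda;\F_p)\neq0$ along an arithmetic progression that does not depend on $p$. For large $p$ this contradicts Theorem~\ref{t:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:further}]
Suppose again that (H1) holds.

(i) We may assume that $M$ is orientable. By the sphere theorem, $M$ is either $S^2\times S^1$ or a connected sum of two manifolds with non-trivial fundamental groups $A_1$ and $A_2$. If $\pi_1(M)$ is $\Z$ or $\Z/2*\Z/2$, Theorem~\ref{t:nilpotent} applies. Otherwise, since $3$-manifold groups are residually finite \cite{AFW}, the groups $A_1,A_2$ have finite quotients of orders $n_1,n_2$ with $(n_1-1)(n_2-1)\geq2$. Consider the finite covering $M'$ associated with the product of these quotients. The connecting sphere lifts to $n_1n_2$ spheres, whose complement has $n_1+n_2$ components. The dual graph has first Betti number $(n_1-1)(n_2-1)$. So $M'$ contains two disjoint spheres whose union does not separate it.

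Let $X$ be the infinite cyclic covering of $M'$ dual to the first sphere. A loop that misses the first sphere and crosses the second one once lifts to loops in $X$. Intersecting with them shows that the infinitely many lifts of the second sphere are linearly independent in $H_2(X;\F_p)$. Spherical classes lie in the image of the suspension, so this contradicts Lemma~\ref{l:suspension}.

(ii) Let $X=N\times S^n\times\R$, and let $z$ be the unit translation of the last factor. The straight segments from $y$ to $zy$ give (H2). The free loop space of $S^n$ is a retract of $\Lambda$, and for every $p$ it has non-zero mod $p$ homology in all degrees that are odd multiples of $n-1$. This contradicts Theorem~\ref{t:main}.
\end{proof}

\end{document}
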